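\documentclass[reqno]{amsproc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1.03in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\UU}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
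\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Chern holonomy with arbitrary torsion]
{A de Rham--Berger theorem for Hermitian--Einstein metrics with arbitrary torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact simply connected complex manifold, and let $g$ be a Hermitian metric whose Chern connection satisfies the Einstein condition with a nonnegative factor. With no assumption on the torsion, we prove that the holonomy group is a product of groups acting on separate irreducible summands, and that each factor is on Berger's K\"ahler list. The only non-K\"ahler feature of the representation is a trivial summand, whose rank is at most the number of symplectic factors. When the canonical bundle is trivial, or the Einstein factor is not identically zero, we determine exactly which representations occur. In particular, the holonomy form of the Beauville--Bogomolov theorem holds for all simply connected non-K\"ahler Calabi--Yau manifolds with polystable tangent bundle.

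Secondly, for an arbitrary fundamental group we give a local normal form for the holomorphic structure defined by the holonomy. When the torsion is parallel we make the decomposition global: apart from a K\"ahler factor, the universal cover fibers over a product of compact hyperk\"ahler orbifolds whose symplectic periods form lattices.
\end{abstract}

\maketitle

\section{Introduction}

In the first part of this paper we classify the holonomy representations of the Chern connection on compact simply connected manifolds, under an Einstein condition. For K\"ahler metrics, de Rham's theorem \cite{deRham} splits the holonomy group into independent irreducible factors, and Berger's theorem \cite{Berger} lists them. Both use the vanishing of the torsion. Yau asked what can be said about a compact Hermitian manifold with reduced holonomy \cite[Problem~87]{Yau93}. Some hypothesis is needed; see \cite{HO} and Section~\ref{subsec:einstein-needed}.

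Ni \cite{Ni} recently found a Berger type list for Hermitian connections with parallel torsion. For parallel Chern torsion he also obtained independent holonomy blocks and a local normal form, extending his work with Zheng \cite{NZ}. Parallel torsion is an overdetermined condition. We replace it by an elliptic equation, which is solvable whenever the tangent bundle is polystable.

Let $(M^n,g)$ be a compact connected Hermitian manifold, $\nabla$ the Chern connection on $T'M=T^{1,0}M$, and
\[
R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}.
\]
Let $\omega$ be any Hermitian form on $M$ and $\{e_k\}$ a local $\omega$-unitary frame. The \emph{Einstein condition} is
\begin{equation}\label{eq:einstein}
\cK:=\sum_k R(e_k,\overline e_k)=\lambda\Id
\end{equation}
for a real function $\lambda$. If $\omega$ is the fundamental form of $g$, then $\cK$ is the second Chern Ricci curvature. We do not require this. By Li and Yau \cite{LY}, if $T'M$ is polystable for a Gauduchon form $\omega$, then \eqref{eq:einstein} has a solution $g$ with $\lambda$ a constant of the same sign as the degree of $T'M$.

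\begin{theorem}[The de Rham--Berger theorem]\label{thm:main}
Let $M$ be compact and simply connected, and let $g$ satisfy \eqref{eq:einstein} with $\lambda\ge0$. Then there are an orthogonal parallel splitting and a product decomposition
\[
T'M=F\oplus E_1\oplus\cdots\oplus E_s,\qquad
\Hol(\nabla)=H_1\times\cdots\times H_s,
\]
where $H_i$ acts irreducibly on $E_i$ and trivially on the other summands. Put $r=\operatorname{rank}F$ and $n_i=\operatorname{rank}E_i$.
\begin{enumerate}
\item[(i)] Suppose $\lambda\equiv0$. Each $H_i$ is $\UU(n_i)$, or $\SU(n_i)$ with $n_i\ge3$, or $\Sp(m_i)$ with $n_i=2m_i$. The bundle $F$ has a frame of commuting parallel holomorphic vector fields. The dual $\C^r$-valued one-form satisfies
\begin{equation}\label{eq:contact}
\dd\theta_0=\sum_i z_i\Omega_i,
\end{equation}
where the $\Omega_i$ are the parallel two-forms of the symplectic summands and the vectors $z_i$ span $\C^r$. Thus $r$ is at most the number of symplectic factors.

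If $K_M$ is trivial, no factor $\UU(n_i)$ occurs. Every representation with only special unitary and symplectic factors, subject to this bound on $r$, is realized.

\item[(ii)] Suppose $\lambda\not\equiv0$. Then $F=0$, and each $H_i$ is $\UU(n_i)$ or the isotropy group of an irreducible compact Hermitian symmetric space $S_i$ of rank at least two. These $S_i$ split off as direct factors of the complex manifold $M$. Every such representation is realized.
\end{enumerate}
\end{theorem}

Since $\omega$ is arbitrary, the theorem has consequences which involve only the complex structure.

\begin{corollary}\label{cor:polystable}
Let $M$ be a compact simply connected complex manifold with trivial canonical bundle. Suppose that $T'M$ is polystable for some Gauduchon metric. Then $T'M=\mathcal O^r\oplus E_1\oplus\cdots\oplus E_s$ as in Theorem~\ref{thm:main}\textup{(i)}, all symmetric powers of each $E_i$ are stable, and
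\[
\sum_p h^{p,0}(M)\,t^p=(1+t)^r\prod_{H_i=\SU(n_i)}(1+t^{n_i})
\prod_{H_i=\Sp(m_i)}(1+t^2+\cdots+t^{2m_i}).
\]
If all holomorphic one-forms are closed, then $r=0$ and the $E_i$ are tangent to the factors of a local product. If $T'M$ is stable, then either $h^{p,0}=0$ for $0<p<n$, or the holomorphic forms are generated by a closed holomorphic symplectic form.
\end{corollary}

For balanced $\omega$, an Einstein factor of either sign can be treated, for any fundamental group.

\begin{theorem}\label{thm:balanced}
Let $M$ be compact, $\dd\omega^{n-1}=0$, and let $g$ satisfy \eqref{eq:einstein} with $\int_M\lambda\,\omega^n\ne0$. Then the identity component of the closure of $\Hol(\nabla)$ is a product of groups acting on separate irreducible summands, with no trivial summand. Each factor is $\UU(n_i)$ or the isotropy group of an irreducible Hermitian symmetric space.
\end{theorem}

In the second part we drop simple connectivity and keep $\lambda\ge0$. The complexified holonomy group defines a holomorphic $G$-structure. Theorem~\ref{thm:normal} shows that it is locally given by a coframe
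\[
\theta_0=\pr\Bigl(\vartheta_L+\sum_i e^{-2f_i}z_i\beta_i\Bigr),\qquad
\theta_i=e^{-f_i}\dd x_i .
\]
Here $\vartheta_L$ is the Maurer--Cartan form of a complex Lie group $L$, the $f_i$ are characters of $L$, and the $\beta_i$ are primitives of constant symplectic forms. This has the same shape as Ni's normal form \cite[Theorem~7.1]{Ni}. The differences are that a homogeneous space of $L$ takes the place of a Lie group, and that the metric need not be adapted to the coframe.

When the torsion is parallel, the metric is adapted, and we can pass from local to global. Ni \cite[Theorem~9.6]{Ni} splits the universal cover of such a compact manifold as $X\times P$, where $X$ is K\"ahler and $T'P$ is the sum of a flat bundle $F$ and symplectic blocks $(E_i,\Omega_i)$. The global structure of $P$ is left open there.

\begin{theorem}[Parallel torsion]\label{thm:global}
Let $(M,g)$ be compact with parallel Chern torsion, and write $\widetilde M=X\times P$ as above. The leaves of $F$ in $P$ are closed. The leaf space is a product $N_1\times\cdots\times N_s$ of compact simply connected hyperk\"ahler orbifolds, one for each block. The periods of $\Omega_i$ on the regular part of $N_i$ form a lattice in $\C$.
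\end{theorem}

The closest earlier result without a torsion hypothesis is due to Biswas and Dumitrescu \cite{BD16}. They apply the Bochner principle to non-K\"ahler Calabi--Yau manifolds with polystable tangent bundle. They show that holomorphic geometric structures of affine type are locally homogeneous, and that rigid ones force an infinite fundamental group; see \cite{BD25} for the semistable case. Together with Cartan's classification of irreducible linear Lie algebras with nonzero prolongation, this essentially gives the irreducible Calabi--Yau case of Theorem~\ref{thm:main}. That classification is also the starting point of Hwang and Mok \cite{HM} on uniruled manifolds.

The new points here are the reducible case, where nothing forces the factors to act independently, the structure of the trivial summand, and the normal form. For projective varieties, the algebraic holonomy of Balaji and Koll\'ar \cite{BK} has been computed by means of K\"ahler--Einstein metrics \cite{Biswas,GGK}. No such metric is available here. Non-K\"ahler manifolds satisfying \eqref{eq:einstein} include the conifold transitions studied in \cite{CPY}.

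Three limitations should be kept in mind.
\begin{enumerate}
\item Theorem~\ref{thm:main} decomposes the holonomy and the local complex geometry. We do not prove that the summands $E_i$ integrate to a global product, except for the symmetric factors and in the setting of Theorem~\ref{thm:global}.
\item Negative $\lambda$ is treated only for balanced $\omega$.
\item We do not decide which representations with factors $\UU(n_i)$ occur when $\lambda\equiv0$ and $K_M$ is nontrivial.
\end{enumerate}

The appendix contains the facts on prolongations that we use.

\section{Chern holonomy as a holomorphic structure}\label{sec:structure}

Fix $p\in M$ and put $V=T'_pM$. Let $H\subset\UU(V)$ be a connected Lie subgroup which contains $\Hol_p(\nabla)$ as a dense subgroup. If $M$ is simply connected we take $H=\Hol_p(\nabla)$, which we do not assume to be closed. In general we take the closure, after passing to the finite cover on which it is connected.

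Let $\fh$ be the Lie algebra of $H$, let $\fg=\fh\oplus\sqrt{-1}\,\fh$, and let $G\subset\mathrm{GL}(V)$ be the connected subgroup with Lie algebra $\fg$. The algebra $\fg$ is reductive. It acts completely reducibly on all tensor spaces, since its submodules are those of $\fh$.

Extending the structure group of the holonomy bundle to $G$ gives a principal $G$-bundle $\cB\to M$, immersed in the frame bundle of $T'M$. Its tangent spaces are sums of the vertical space $\fg$ and the horizontal spaces of $\nabla$. The latter are complex subspaces, because the Chern connection form has type $(1,0)$. Hence $\cB$ is a holomorphic $G$-structure. For a $G$-module $U$, write $U(M)$ for the associated bundle. Its sections are the equivariant maps $\cB\to U$.

\begin{lemma}[Bochner principle]\label{lem:bochner}
Assume \eqref{eq:einstein} with $\lambda\ge0$, and let $U$ be a submodule of $V^{\otimes a}\otimes(V^*)^{\otimes b}$. If $a\le b$ or $\lambda\equiv0$, every holomorphic section of $U(M)$ is parallel. As a map $\cB\to U$ it is constant, with $G$-invariant value. If $a<b$ and $\lambda\not\equiv0$, it is zero.
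\end{lemma}

\begin{proof}
A holomorphic section $\xi$ satisfies
\[
\omega^{k\bar l}\partial_k\partial_{\bar l}|\xi|^2=|\nabla\xi|^2+(b-a)\lambda|\xi|^2 .
\]
By the strong maximum principle $|\xi|$ is constant, so both terms on the right vanish. A parallel section is constant on the holonomy bundle. Its value is fixed by $\Hol_p(\nabla)$, hence by $H$ and by $G$.
\end{proof}

Let
\[
\delta:V^*\otimes\fg\to\Lambda^2V^*\otimes V,\qquad
\delta\alpha(x,y)=\alpha(x)y-\alpha(y)x .
\]
Its kernel is the prolongation $\fg^{(1)}$. The following statement is proved in Appendix~\ref{sec:appendix}.

\begin{proposition}\label{prop:blocks}
There is an orthogonal decomposition $V=V_0\oplus V_1\oplus\cdots\oplus V_s$ into $\fg$-modules, and a decomposition $\fg=\fg_0\oplus\fg_1\oplus\cdots\oplus\fg_s$ into ideals, with the following properties.
\begin{enumerate}
\item For $i\ge1$, $\fg_i$ acts irreducibly on $V_i$ and trivially on the other summands. It is of one of two types.

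\emph{Traceless type:} $\fg_i=\fsl(V_i)$ with $\dim V_i\ge3$, or $\fg_i=\fsp(V_i,\sigma_i)$ for a symplectic form $\sigma_i$.

\emph{Scaling type:} $\fg_i=\gl(V_i)$, or $\fg_i$ is the complexified isotropy algebra of an irreducible compact Hermitian symmetric space $S_i$ of rank at least two. In both cases $\Id_{V_i}\in\fg_i$.
\item For $i\ge1$, $\fg_0$ acts on $V_i$ by scalars, and by zero if $\fg_i$ is of scaling type.
\item $\fg^{(1)}\subset V^*\otimes(\fg_1\oplus\cdots\oplus\fg_s)$.
\end{enumerate}
\end{proposition}

Nothing is claimed yet about the action of $\fg_0$ on $V_0$. For $i\ge1$ let $G_i$ be the connected group of $\fg_i$, and put
\[
G'=G_1\times\cdots\times G_s,\qquad F=V_0(M),\qquad E_i=V_i(M).
\]
Let $\theta=(\theta_0,\theta_1,\ldots,\theta_s)$ be the tautological $V$-valued form on $\cB$. Fix a $G$-invariant complement $W$ of the image of $\delta$.

\begin{proposition}\label{prop:connection}
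Locally on $M$, the bundle $\cB$ has holomorphic connections $\gamma=\gamma_0+\gamma_1+\cdots+\gamma_s$ whose torsion $\tau$, defined by
\begin{equation}\label{eq:first}
\dd\theta+\gamma\wedge\theta=\tfrac12\tau(\theta,\theta),
\end{equation}
takes values in $W$. The map $\tau$ and the $\fg_0$-component $\gamma_0$ are independent of the choice. Thus they are globally defined, and so is the holomorphic map $\kappa:\cB\to\Lambda^2V^*\otimes\fg_0$ given by
\begin{equation}\label{eq:second}
\dd\gamma_0+\tfrac12[\gamma_0,\gamma_0]=\tfrac12\kappa(\theta,\theta).
\end{equation}
\end{proposition}

\begin{proof}
Holomorphic connections exist locally. Replacing $\gamma$ by $\gamma+\alpha(\theta)$, with $\alpha$ an equivariant map to $V^*\otimes\fg$, changes the torsion by $\delta\alpha$. An equivariant right inverse of $\delta$ on its image therefore moves the torsion into $W$. Two connections normalized in this way have the same torsion and differ by a map to $\fg^{(1)}$. By Proposition~\ref{prop:blocks}(3) they have the same $\gamma_0$. The left side of \eqref{eq:second} is the $\fg_0$-component of the curvature of $\gamma$, so it is horizontal.
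\end{proof}

In particular, $\gamma_0$ is a global holomorphic connection on $U(M)$ whenever $G'$ acts trivially on $U$.

\begin{proof}[Proof of Theorem~\ref{thm:balanced}]
Let $E$ be $F$, if it is nonzero, or a summand $E_i$ of traceless type. Then $\gamma_0$ is a holomorphic connection on $\det E$. It differs from the Chern connection by a $(1,0)$-form $\alpha$, so the Chern curvature of $\det E$ is $\bar\partial\alpha$. Since $\omega^{n-1}$ is closed, $\int_M\bar\partial\alpha\wedge\omega^{n-1}=0$. By \eqref{eq:einstein}, this integral is a nonzero multiple of $\int_M\lambda\,\omega^n$, a contradiction.

So $V_0=0$ and all blocks are of scaling type. Then $\fg_0$ acts trivially on $V$, and is zero. Finally, $\fh=\fg\cap\mathfrak u(V)$ is the sum of the compact forms $\fg_i\cap\mathfrak u(V_i)$.
\end{proof}

\section{The algebra of the intrinsic torsion}\label{sec:algebra}

In Sections~\ref{sec:algebra}--\ref{sec:simply} we assume \eqref{eq:einstein} with $\lambda\ge0$. The Chern torsion is in general neither parallel nor holomorphic. The tensors $\tau$ and $\kappa$, however, are holomorphic, so Lemma~\ref{lem:bochner} makes them constant and $G$-invariant. They vanish if $\lambda\not\equiv0$. They play the role which the parallel torsion has in \cite[Proposition~6.1]{Ni}.

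Put
\[
\fl=\fg_0\oplus V_0,\qquad \vartheta=\gamma_0+\theta_0 .
\]
If $\fg_i$ is symplectic, put $\Omega_i=\frac12\sigma_i(\theta_i,\theta_i)$. Otherwise put $\Omega_i=0$.

\begin{proposition}\label{prop:equations}
There are a Lie bracket on $\fl$, extending the bracket of $\fg_0$ and its action on $V_0$, vectors $z_i\in\fl$, and linear forms $\mu_i\in\fl^*$, such that
\begin{align}
\dd\vartheta+\tfrac12[\vartheta,\vartheta]&=\sum_i z_i\Omega_i,\label{eq:vartheta}\\
\dd\theta_i+\gamma_i\wedge\theta_i+\mu_i(\vartheta)\wedge\theta_i&=0\qquad(i\ge1)\label{eq:thetai}
\end{align}
for suitable local $\fg_i$-valued forms $\gamma_i$. The algebra $\fg_0$ acts on $V_i$ by $\mu_i$. We have $z_i=0$ unless $\fg_i$ is symplectic, and $\mu_i=0$ if $\fg_i$ is of scaling type. Moreover,
\begin{equation}\label{eq:relations}
\mu_i([\fl,\fl])=0,\qquad \mu_i(z_j)=0,\qquad [x,z_i]=2\mu_i(x)z_i
\end{equation}
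for all $i,j$ and all $x\in\fl$. In particular, the span $\fz$ of the $z_i$ is an abelian ideal, and the forms $\mu_i(\vartheta)$ are closed.
\end{proposition}

\begin{proof}
Write $\tau=\tau_0+\tau_1+\cdots+\tau_s$ according to the values. The group $G'$ acts trivially on $\fl$, so $\tau_0+\kappa$ lies in $(\Lambda^2V^*)^{G'}\otimes\fl$. The space $(\Lambda^2V^*)^{G'}$ is the sum of $\Lambda^2V_0^*$ and the lines $\C\sigma_i$ of the symplectic blocks. Let $z_i$ be the coefficient of $\sigma_i$. For $u,v\in V_0$ set
\[
[u,v]=-\tau_0(u,v)-\kappa(u,v).
\]
Then \eqref{eq:first} and \eqref{eq:second} give \eqref{eq:vartheta}, for a bracket which so far is only skew.

Next consider $\tau_i\in(\Lambda^2V^*\otimes V_i)^{G'}$. Invariance under $G_i$ requires an argument in $V_i$. Invariance under $G_j$ excludes an argument in $V_j$ for $j\ne0,i$. The group $G_i$ contains a scalar different from $1$, which excludes two arguments in $V_i$. By Schur's lemma the only remaining component is $\tau_i(u,x)=\nu_i(u)x$, for $u\in V_0$ and $x\in V_i$.

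Define $\mu_i$ to be $-\nu_i$ on $V_0$, and on $\fg_0$ to be the scalar by which $\fg_0$ acts on $V_i$. This gives \eqref{eq:thetai}. For a block of scaling type, $\mu_i$ vanishes on $\fg_0$. In that case we absorb $\mu_i(\vartheta)\Id_{V_i}$ into $\gamma_i$ and set $\mu_i=0$.

For a symplectic block, $\gamma_i$ preserves $\sigma_i$, so \eqref{eq:thetai} gives $\dd\Omega_i=-2\mu_i(\vartheta)\wedge\Omega_i$. Differentiating \eqref{eq:vartheta} now yields
\[
\tfrac12[[\vartheta,\vartheta],\vartheta]
=\sum_i\Omega_i\wedge\bigl([z_i,\vartheta]+2\mu_i(\vartheta)z_i\bigr).
\]
The components of $\vartheta,\theta_1,\ldots,\theta_s$ are pointwise independent. Hence the left side and each term on the right vanish separately. This is the Jacobi identity together with the last relation in \eqref{eq:relations}. Taking $x=z_i$ there gives $\mu_i(z_i)=0$.

Finally, let $\fg_i$ be of traceless type, and put $\Gamma_i=\dd\gamma_i+\gamma_i\wedge\gamma_i$. Differentiating \eqref{eq:thetai} gives
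\[
\bigl(\Gamma_i+\mu_i(\dd\vartheta)\Id\bigr)\wedge\theta_i=0 .
\]
Evaluate this on two vectors $Y_1,Y_2\in\ker\theta_i$ and an arbitrary third vector. We obtain
\[
\Gamma_i(Y_1,Y_2)+\mu_i(\dd\vartheta(Y_1,Y_2))\Id=0 .
\]
Since $\Gamma_i$ is traceless, $\mu_i(\dd\vartheta)$ vanishes on $\ker\theta_i$. By \eqref{eq:vartheta} this means that $\mu_i([\fl,\fl])=0$ and that $\mu_i(z_j)=0$ for $j\ne i$. The last assertions follow from \eqref{eq:relations} and \eqref{eq:vartheta}.
\end{proof}

\section{A local normal form}\label{sec:normal}

\subsection{The data}

Let $L$ be the simply connected complex Lie group with Lie algebra $\fl$. Let $\vartheta_L$ be its left Maurer--Cartan form, so that $\dd\vartheta_L+\frac12[\vartheta_L,\vartheta_L]=0$. By \eqref{eq:relations}, $\mu_i$ integrates to an additive character $f_i:L\to\C$ with $\dd f_i=\mu_i(\vartheta_L)$.

Let $Y\subset L$ be a small complex submanifold through the identity with tangent space $V_0$. Let $\pr:\fl\to V_0$ be the projection along $\fg_0$. Denote by $x_i$ the linear coordinate on $V_i$. For a symplectic block put $\beta_i=\frac12\sigma_i(x_i,\dd x_i)$, and otherwise put $\beta_i=0$.

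\begin{theorem}[Local normal form]\label{thm:normal}
Let $M$ be compact and let $g$ satisfy \eqref{eq:einstein} with $\lambda\ge0$. Pass to the finite cover of Section~\ref{sec:structure}. Near every point there is a holomorphic chart with values in $Y\times V_1\times\cdots\times V_s$ in which the coframe
\begin{equation}\label{eq:normal}
\theta_0=\pr\Bigl(\vartheta_L+\sum_ie^{-2f_i}z_i\beta_i\Bigr),\qquad
\theta_i=e^{-f_i}\dd x_i
\end{equation}
is a section of $\cB$. In particular, $g=|u\theta|^2$ in this chart, for a smooth map $u$ with values in $G$.
\end{theorem}

\subsection{The transverse structures}

Fix $b\in\cB$ and work in a small neighborhood of $b$. Let $h_i$ be the holomorphic function with $\dd h_i=\mu_i(\vartheta)$ and $h_i(b)=0$. Put $\varphi_i=e^{h_i}\theta_i$. Then \eqref{eq:thetai} becomes
\begin{equation}\label{eq:phi}
\dd\varphi_i=-\gamma_i\wedge\varphi_i .
\end{equation}

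\begin{lemma}\label{lem:flat}
Near $b$ there are a holomorphic submersion $x_i$ to $V_i$ and a holomorphic map $a_i$ to $G_i$ such that $\varphi_i=a_i\,\dd x_i$, $x_i(b)=0$ and $a_i(b)=1$.
\end{lemma}

\begin{proof}
By \eqref{eq:phi}, $\ker\varphi_i$ is a foliation. For a holomorphic vector field $Z$ tangent to it, $\mathcal L_Z\varphi_i=-\gamma_i(Z)\varphi_i$. Hence $\varphi_i$ is the product of a $G_i$-valued function and the pullback of a coframe on the local leaf space $N$, namely the restriction of $\varphi_i$ to a transversal. This coframe defines a $G_i$-structure on $N$, which is torsion free by \eqref{eq:phi}. We must show that this structure is locally the constant one on $V_i$.

For $\gl(V_i)$ and $\fsl(V_i)$ this is elementary. For $\fsp(V_i)$ it is Darboux's theorem.

In the remaining case let $\fs=V_i\oplus\fg_i\oplus V_i^*$ be the graded Lie algebra of holomorphic vector fields of $S_i$. A $G_i$-structure has a natural curvature invariant, the harmonic curvature of its normal Cartan connection. It takes values in a subquotient of the $G_i$-module $\Lambda^2V_i^*\otimes\fs$. It vanishes exactly when the structure is locally isomorphic to that of $S_i$; see \cite{Ochiai} and \cite[Sections~3.1 and~4.1]{CS}.

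Here $\mu_i=0$, so $\varphi_i=\theta_i$, and the structures on the local leaf spaces are all induced by $\cB$. By naturality their harmonic curvatures pull back to one global holomorphic section of a bundle associated with $\cB$. Its irreducible components are tensors with more covariant than contravariant indices. By Lemma~\ref{lem:bochner} its value is $G$-invariant. But $\Id_{V_i}\in\fg$ acts on $\Lambda^2V_i^*\otimes\fs$ with eigenvalues $-1,-2,-3$. So the curvature vanishes. On the open cell $V_i\subset S_i$, the structure of $S_i$ is the constant one.

The normalizations at $b$ are achieved by an affine change of $x_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:normal}}

The integration follows the pattern of \cite[Section~7.3]{Ni}. For a symplectic block, Lemma~\ref{lem:flat} gives $e^{2h_i}\Omega_i=\dd\beta_i$. Put
\[
\widehat\vartheta=\vartheta-\sum_ie^{-2h_i}z_i\beta_i .
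\]
By \eqref{eq:relations},
\begin{align*}
\dd\widehat\vartheta&=\dd\vartheta-\sum_iz_i\Omega_i+2\sum_ie^{-2h_i}z_i\,\mu_i(\vartheta)\wedge\beta_i,\\
\tfrac12[\widehat\vartheta,\widehat\vartheta]&=\tfrac12[\vartheta,\vartheta]-2\sum_ie^{-2h_i}z_i\,\mu_i(\vartheta)\wedge\beta_i .
\end{align*}
The sum is zero by \eqref{eq:vartheta}. Thus there is a local holomorphic map $\ell$ to $L$, sending $b$ to the identity, with $\ell^*\vartheta_L=\widehat\vartheta$. Since $\mu_i(\widehat\vartheta)=\mu_i(\vartheta)$, we have $h_i=f_i\circ\ell$.

Consider the map $(\ell,(x_i),(a_i))$ to $L\times\prod V_i\times G'$. Source and target have the same dimension. A vector killed by $\dd\ell$ and by all $\dd x_i$ is killed by $\vartheta$ and by all $\theta_i$. So it is tangent to a $G'$-orbit. Along these orbits $h_i$ and $x_i$ are constant, and the equivariance of $\theta_i$ shows that $(a_i)$ is an immersion. Hence the map is a local biholomorphism.

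Let $\Sigma$ be the submanifold defined by $\ell\in Y$ and $a_i=1$ for all $i$. On $\Sigma$, the tautological form is given by \eqref{eq:normal}. At $b$ we have $\beta_i=0$, so this is a coframe on $\Sigma$ near $b$. Therefore $\Sigma$ is a local section of $\cB$, with coordinates $(\ell,x_1,\ldots,x_s)$. The formula for $g$ holds because $\cB$ contains local unitary frames. \qed

\begin{corollary}
In Theorem~\ref{thm:normal}, suppose that $H$ is irreducible. Then either $H$ is one of $\UU(n)$, $\SU(n)$, $\Sp(m)$, $\Sp(m)\UU(1)$, or $\cB$ is locally the structure of a Hermitian symmetric space, or $\cB$ is locally the invariant structure of a complex homogeneous space with isotropy algebra $\fg$.
\end{corollary}

\begin{proof}
If $V=V_1$, then $\fg$ is $\fg_1$ or $\fg_1\oplus\C\Id$, and Lemma~\ref{lem:flat} applies. Otherwise $V=V_0$, and \eqref{eq:normal} reads $\theta=\pr\vartheta_L$.
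\end{proof}

\section{The simply connected case}\label{sec:simply}

Now $M$ is simply connected and $H=\Hol_p(\nabla)$. The main point is that $\fg_0$ vanishes.

\begin{lemma}\label{lem:zero}
If $\lambda\equiv0$, then $\fg_0=0$, all $\mu_i$ vanish, and $\fl=V_0=\fz$.
\end{lemma}

\begin{proof}
Let $U$ be a tensorial $G$-module on which $G'$ acts trivially. Let $\varrho$ be a representation of $\fl$ on $U$ which extends the action of $\fg_0$ and vanishes on $\fz$. Then $\dd+\varrho(\vartheta)$ is a holomorphic connection on $U(M)$, and it is flat by \eqref{eq:vartheta}. Since $M$ is simply connected, its flat sections span $U(M)$. By Lemma~\ref{lem:bochner} each of them is a constant map $\xi:\cB\to U$. The equation $\dd\xi+\varrho(\vartheta)\xi=0$ then gives $\varrho=0$.

Apply this first to $U=\det V_i$ and $\varrho=n_i\mu_i$, for a block of traceless type. We get $\mu_i=0$ for all $i$. By \eqref{eq:relations}, $\fz$ is central in $\fl$. Next apply it to the adjoint action on $U=\fl/\fz$. We get $[\fl,\fl]\subset\fz$.

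Thus $\fg_0$ acts trivially on $\fz$ and on $\fl/\fz$. By complete reducibility it acts trivially on $\fl$, hence on $V_0$. It acts on $V_i$ by $\mu_i=0$. So $\fg_0=0$.

It follows that $\vartheta=\theta_0$ is $G$-invariant and descends to $M$. Let $\zeta\in V_0^*$ vanish on $\fz$. By \eqref{eq:vartheta}, $\zeta(\theta_0)$ is a closed holomorphic one-form. It is the differential of a holomorphic function on the compact manifold $M$, so it is zero. Hence $\zeta=0$, and $V_0=\fz$.
\end{proof}

\begin{lemma}\label{lem:positive}
If $\lambda\not\equiv0$, then $V_0=0$, $\fg_0=0$, and all blocks are of scaling type.
\end{lemma}

\begin{proof}
Here $\kappa=0$, so $\gamma_0$ is flat. Therefore $F^*$ is holomorphically trivial, and so is $\det E_i^*$ for each block of traceless type. By Lemma~\ref{lem:bochner} these bundles have no nonzero holomorphic sections. So $V_0=0$ and there is no such block. Then $\fg_0=0$ by Proposition~\ref{prop:blocks}(2).
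\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In both cases $\fg=\fg_1\oplus\cdots\oplus\fg_s$. The $V_i$ are orthogonal, so $\fh=\fg\cap\mathfrak u(V)$ is the sum of the compact forms $\fg_i\cap\mathfrak u(V_i)$. As $H$ is connected, it is the product of the corresponding groups $H_i$.

Suppose that $\fg_i$ belongs to a Hermitian symmetric space $S_i$ of rank at least two. By the proof of Lemma~\ref{lem:flat}, the foliation of $M$ tangent to the summands other than $E_i$ is defined by local submersions to $S_i$ which respect the $G_i$-structures. Local automorphisms of the structure of $S_i$ extend to $S_i$ \cite[Section~1.5.2]{CS}. Since $M$ is simply connected, these submersions continue to a holomorphic submersion $\pi_i:M\to S_i$. It is onto, and $E_i\cong\pi_i^*T'S_i$.

(i) Let $\lambda\equiv0$. The space $S_i$ has nonzero holomorphic vector fields with zeros. Their pullbacks would be nonparallel holomorphic sections of $E_i$, contrary to Lemma~\ref{lem:bochner}. So there is no symmetric block, and the list of factors follows from Proposition~\ref{prop:blocks}.

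By Lemma~\ref{lem:zero}, $\fl$ is abelian and spanned by the $z_i$. Thus \eqref{eq:vartheta} is \eqref{eq:contact}. The bundle $F$ is integrable by \eqref{eq:thetai}, and $\dd\theta_0$ vanishes on it. So the frame of $F$ dual to $\theta_0$ commutes. A holomorphic volume form on $M$ is parallel, which excludes the factors $\UU(n_i)$.

(ii) Let $\lambda\not\equiv0$. By Lemma~\ref{lem:positive}, $F=0$ and the factors are as stated. By \eqref{eq:thetai}, every sum of bundles $E_i$ is integrable. Let $S$ be the product of the spaces $S_i$. The sum of the symmetric summands is a flat holomorphic Ehresmann connection for the proper submersion $(\pi_i):M\to S$. Since $S$ is simply connected, $M$ is biholomorphic to the product of $S$ and a fiber.

The realizations are given in Section~\ref{subsec:realization}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:polystable}]
The degree of $T'M$ is zero, so \cite{LY} gives a solution of \eqref{eq:einstein} with $\lambda=0$. The symmetric powers of the standard representations of $\SU(n_i)$ and $\Sp(m_i)$ are irreducible. An irreducible Hermitian--Einstein bundle is stable \cite[Theorem~2.3.2]{LT}.

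By Lemma~\ref{lem:bochner}, the algebra of holomorphic forms is
\[
(\Lambda V^*)^H=\Lambda V_0^*\otimes\bigotimes_i(\Lambda V_i^*)^{H_i}.
\]
This gives the formula for $h^{p,0}$. If $r>0$, then $\theta_0$ is not closed, by \eqref{eq:contact}. If $r=0$, then \eqref{eq:normal} reads $\theta_i=\dd x_i$, which is a local product. If $T'M$ is stable, there is only one summand. It cannot be $F$, because of the bound on $r$.
\end{proof}

\section{Realizations and examples}\label{sec:examples}

\subsection{The representations of Theorem~\ref{thm:main}}\label{subsec:realization}

Products of projective spaces and compact Hermitian symmetric spaces, with K\"ahler--Einstein metrics of the same constant, realize all representations in (ii). For (i), the groups $\SU(n)$ and $\Sp(m)$ are realized by Ricci-flat K\"ahler metrics \cite{Yau78,Beauville}. By taking products, it remains to realize $\Sp(m)$ acting on $\C\oplus\C^{2m}$. For $m=1$ this is the example of \cite{BD25} and \cite[Section~10]{Ni}, and the same construction works for all $m$.

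Let $N$ be the Hilbert scheme of $m$ points on a K3 surface of Picard number $20$. Its symplectic form $\Omega$ has the same periods as that of the surface \cite{Beauville}. They form a lattice $\Lambda\subset\C$.

On a good Stein cover write $\Omega=\dd\beta_a$ and $\beta_a-\beta_b=\dd f_{ab}$, with $\beta_a$ and $f_{ab}$ holomorphic. The constants $f_{ab}+f_{bc}+f_{ca}$ represent $[\Omega]$ up to sign. After adding constants to the $f_{ab}$, we may assume that they lie in $\Lambda$. The $f_{ab}$ then define a principal $\C/\Lambda$-bundle $\pi:Q_m\to N$. It has a holomorphic connection form $\theta$ with $\dd\theta=\pi^*\Omega$. The boundary map $\pi_2(N)\to\Lambda$ is the period map up to sign, so $Q_m$ is simply connected.

Let $k$ be a hyperk\"ahler metric on $N$, and put $g=\pi^*k+|\theta|^2$. Then $T'Q_m=\mathcal O\oplus\pi^*T'N$ is an orthogonal holomorphic splitting. The Chern connection is the sum of the trivial connection and the pullback of the Levi-Civita connection. Its second Ricci curvature vanishes, and its holonomy is $\Sp(m)$.

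\subsection{The Einstein condition is needed}\label{subsec:einstein-needed}

The tangent bundle of the compact simply connected manifold $Q_1^r$ has a summand $\mathcal O^r$. Let $\fk\subset\mathfrak u(r)$ be any subalgebra, and let $\{A_a\}$ be a basis of $\sqrt{-1}\,\fk$. Choose nonzero real functions $\phi_a$ supported in disjoint small balls, and replace the metric on $\mathcal O^r$ by $\exp(\sum\phi_aA_a)$.

In the natural unitary frame, the Chern connection form of this summand is $\frac12\sum(\partial\phi_a-\bar\partial\phi_a)A_a$. It takes values in $\fk$ and vanishes outside the balls. On the $a$-th ball, it and its nonzero curvature are multiples of $A_a$. So the holonomy algebra of the summand is $\fk$.

\subsection{Simple connectivity is needed}

Qin and Tian \cite{QT} constructed nonflat metrics with vanishing Chern Ricci curvatures on compact quotients of the quadric $\mathrm{SO}(8,\C)/\mathrm{SO}(7,\C)$. The holomorphic Riemannian metric of the quadric is parallel by Lemma~\ref{lem:bochner}. So the restricted holonomy is a nontrivial subgroup of $\mathrm{SO}(7)$. No nontrivial group in Theorem~\ref{thm:main} preserves a nondegenerate quadratic form. In these examples $V=V_0$ and $\fg=\fg_0\ne0$.

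\section{Parallel torsion: the global decomposition}\label{sec:global}

Let $(M,g)$ be compact with parallel Chern torsion. By Lemma~\ref{lem:bochner}, this includes all compact metrics with holomorphic torsion and vanishing second Ricci curvature.

We use the following results of Ni \cite[Theorem~7.1, Corollary~9.2, Theorem~9.6]{Ni}. The universal cover is a Hermitian product $X\times P$. Here $X$ is K\"ahler, and
\[
T'P=F\oplus E_1\oplus\cdots\oplus E_s,
\]
where $F$ has a parallel frame and the $E_i$ are nontrivial irreducible summands with independent holonomy. The parallel frame spans a Lie algebra $\mathfrak a$ of holomorphic vector fields. The dual $\mathfrak a$-valued form $\theta$ vanishes on the $E_i$, and locally
\[
g=|\theta|^2+\sum_ik_i,\qquad \dd\theta=\tfrac12[\theta,\theta]+\sum_iz_i\Omega_i .
\]
The $z_i\in\mathfrak a$ are nonzero and central. The $(k_i,\Omega_i)$ are hyperk\"ahler structures on the factors of the local leaf spaces of $F$, and $\nabla$ restricts on $E_i$ to the Levi-Civita connection of $k_i$. The factor $X$ collects the blocks with $z_i=0$, so the splitting is preserved by the deck group.

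Thus $F$ defines a Riemannian foliation of the complete simply connected manifold $P$. We may assume that its real codimension $q$ is positive. The foliation is transversely Ricci flat, it has no nonzero parallel normal field, and it is preserved by a cocompact group of isometries.

We use the standard facts on complete Riemannian foliations \cite{Molino,AC}. In particular, the distance $\bar d(x,y)$ from $x$ to the leaf of $y$ is a pseudo-distance which is constant along leaves. It is realized by horizontal geodesics, and curves in local leaf spaces have horizontal lifts of the same length.

\begin{lemma}\label{lem:bounded}
The pseudo-distance $\bar d$ is bounded.
\end{lemma}

\begin{proof}
We follow the proof of the Cheeger--Gromoll theorem in \cite{EH}. Suppose that $\bar d$ is unbounded. Move the midpoints of longer and longer minimizing horizontal geodesics into a compact set. In the limit we obtain a horizontal geodesic $c:\R\to P$ with $\bar d(c(t),c(t'))=|t-t'|$. The functions
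\[
b_\pm(x)=\lim_{t\to\infty}\bigl(\bar d(x,c(\pm t))-t\bigr)
\]
are constant on leaves. They satisfy $b_++b_-\ge0$, with equality on $c$.

From each point $x$, a limit of minimizing geodesics gives a $\bar d$-minimizing horizontal ray $c_x$ such that
\[
b_+(y)\le b_+(x)+\bar d(y,c_x(t))-t
\]
for all $y$ and all $t>0$. This ray has no conjugate points for the transverse metric. Otherwise a shorter curve in a chain of local leaf spaces would lift to $P$.

So the transverse exponential map at $c_x(t)$ defines a smooth function $\rho$ on the local leaf space at $x$, with
\[
\rho\ge\bar d(\,\cdot\,,c_x(t)),\qquad \rho(x)=t,\qquad \Delta\rho(x)\le(q-1)/t .
\]
The last inequality is the Laplacian comparison for Ricci-flat metrics. Hence $b_+$ is superharmonic in the barrier sense on the local leaf spaces, and so is $b_-$.

The strong maximum principle gives $b_++b_-\equiv0$. Then $b_+$ is smooth and harmonic, with gradient of length one. By Bochner's formula its gradient is a parallel normal field. This is a contradiction.
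\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Since $P$ is complete and simply connected, Molino's theory describes the leaf closures as the orbits of an algebra of globally defined transverse Killing fields. Let $\xi$ be such a field. The function $|\xi|^2$ is constant on leaf closures. By Lemma~\ref{lem:bounded}, all of these meet a fixed compact set, so $|\xi|^2$ attains its maximum. On the local leaf spaces we have $\Delta|\xi|^2=2|\nabla\xi|^2$. Therefore $\xi$ is parallel, and hence zero.

Thus the leaves are closed, and the leaf space is a compact Ricci-flat K\"ahler orbifold. Its orbifold fundamental group is a quotient of $\pi_1(P)$, so it is trivial. The de Rham theorem for orbifolds \cite{Campana} splits it as $N_1\times\cdots\times N_s$, according to the summands $E_i$.

The local isotropy groups of $N_i$ are symplectic, so its singular set has complex codimension at least two. Hence the regular part $N_i^\circ$ is simply connected, and $H_2(N_i^\circ,\Z)=\pi_2(N_i^\circ)$.

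Let $Z_i$ be the parallel vector field corresponding to $z_i$. It is bounded, so it generates a locally free action of $\C$. This action preserves the $E_j$, because $z_i$ is central. The distribution $E_i\oplus\C Z_i$ is integrable. Let $I$ be an integral manifold through a point over the regular part of the leaf space. On $I$ we have $\theta=z_i\alpha$, where $\alpha(Z_i)=1$ and $\dd\alpha=\Omega_i$. Since the action commutes with horizontal transport, all points of $I$ over $N_i^\circ$ have the same discrete stabilizer $\Lambda\subset\C$.

Take a sphere in $N_i^\circ$ and lift its meridians horizontally from one pole. This gives a disc in $I$ whose boundary is a closed curve in one $Z_i$-orbit. By Stokes' theorem, the period of $\Omega_i$ on the sphere is the integral of $\alpha$ along this curve. So it lies in $\Lambda$, and the group of periods is discrete.

For $a\in\C\setminus\{0\}$, the form $\operatorname{Re}(a\Omega_i)$ is symplectic on the compact orbifold $N_i$, so its class is nonzero. It remains nonzero on $N_i^\circ$, because the singular set has real codimension at least four. Hence the periods span $\C$ over $\R$, and they form a lattice.
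\end{proof}

When $N_i$ is a smooth K3 surface, the lattice condition says that its Picard number is $20$. So the arithmetic assumption in the example $Q_1$ is forced by parallel torsion.

\appendix
\section{The algebraic facts on prolongations}\label{sec:appendix}

We use the following classical theorem of Cartan \cite{Cartan} and Kobayashi--Nagano \cite{KN}. An irreducible complex Lie algebra $\mathfrak b\subset\gl(U)$ with $\mathfrak b^{(1)}\ne0$ is one of $\gl(U)$, $\fsl(U)$, $\fsp(U)$, $\fsp(U)\oplus\C\Id$, or the complexified isotropy algebra of an irreducible compact Hermitian symmetric space of rank at least two. For $\dim U\ge4$, the algebras $\fsp(U)\oplus\C\Id$ and $\fsp(U)$ have the same prolongation.

The reduction of the completely reducible case to this theorem is elementary, and we include it.

\begin{proof}[Proof of Proposition~\ref{prop:blocks}]
Choose an orthogonal decomposition $V=\bigoplus U_a$ into irreducible $\fg$-modules. Let $\alpha\in\fg^{(1)}$, and let $x\in U_a$ and $y\in U_b$ with $a\ne b$. The vector $\alpha(x)y=\alpha(y)x$ lies in $U_a\cap U_b$, so it is zero. Thus for $x\in U_a$, the endomorphism $\alpha(x)\in\fg$ is supported on $U_a$.

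Let $\mathfrak b_a$ be the span of these endomorphisms, for all $\alpha\in\fg^{(1)}$ and $x\in U_a$. It is an ideal of $\fg$, since $\fg^{(1)}$ and $U_a$ are $\fg$-modules. The restriction of each $\alpha$ to $U_a$ belongs to $\mathfrak b_a^{(1)}$.

Suppose that $\mathfrak b_a\ne0$. Since $\fg$ is reductive, it is the direct sum of $\mathfrak b_a$ and a commuting ideal. Hence $U_a$ is a sum of isomorphic irreducible $\mathfrak b_a$-modules. Assume that there are at least two. For $x$ in one of them, the argument above shows that $\alpha(x)$ vanishes on another. It then vanishes on all of them, since they are isomorphic. This would give $\mathfrak b_a=0$. So $\mathfrak b_a$ is irreducible on $U_a$.

The algebra $\mathfrak b_a$ is spanned by the values of its prolongation, so it is not $\fsp(U_a)\oplus\C\Id$ with $\dim U_a\ge4$. By the theorem quoted above, it is of traceless or of scaling type.

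Let $(\fg_i,V_i)$, for $1\le i\le s$, be the pairs $(\mathfrak b_a,U_a)$ with $\mathfrak b_a\ne0$. Let $V_0$ be the sum of the remaining $U_a$. This gives (1) and (3).

A complementary ideal of $\fg_1\oplus\cdots\oplus\fg_s$ commutes with each $\fg_i$. By Schur's lemma it acts on $V_i$ by scalars. For each block of scaling type, subtract from its elements the corresponding multiple of $\Id_{V_i}\in\fg_i$. The result is a complementary ideal $\fg_0$ which satisfies (2).
\end{proof}

\end{document}
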